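\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\def\bG{\mathbf{G}}
\def\bH{\mathbf{H}}
\def\bL{\mathbf{L}}
\def\bA{\mathbf{A}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fs{\mathfrak{s}}
\def\fl{\mathfrak{l}}
\def\fa{\mathfrak{a}}
\def\fz{\mathfrak{z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\e{\varepsilon}
\def\WF{\mathrm{WF}}
\def\Ad{\mathrm{Ad}}
\def\ad{\mathrm{ad}}
\def\tr{\mathrm{tr}}
\def\dist{\mathrm{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Local Integrability of Relative Characters on $p$-adic Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a reductive group over a non-archimedean local field $F$ of characteristic zero, and let $H$ be the fixed group of an involution.
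We show that the relative characters of $G/H$ are locally integrable over every finite extension of $F$ if and only if the restricted root multiplicities satisfy Sekiguchi's condition $m_\alpha+m_{2\alpha}\leq 2$.
Under this condition we also show that Fourier transforms of orbital integrals are locally integrable, and that regular semisimple orbital integrals are dense in the invariant distributions.
This extends Harish-Chandra's regularity theorem, previously known for a few families of symmetric spaces, to the largest class which is stable under extension of the field.
\end{abstract}

\tableofcontents

\section{Introduction}

\begin{definition}
Let $F$ be a non-archimedean local field of characteristic zero.
A symmetric pair over $F$ is a connected reductive $F$-group $\bG$ together with an involution $\theta$ defined over $F$.
We put $\bH=\bG^\theta$, $G=\bG(F)$ and $H=\bH(F)$.
We write $\fg=\fh\oplus\fs$ for the decomposition of the Lie algebra of $G$ into the $+1$ and $-1$ eigenspaces of $\theta$.
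\end{definition}

\begin{definition}
Let $\pi$ be a smooth complex representation of $G$ of finite length, with contragredient $\widetilde\pi$.
Let $\ell,\widetilde\ell$ be $H$-invariant linear forms on $\pi,\widetilde\pi$.
For a test function $\varphi$ on $G$, the form $\ell\circ\pi(\varphi)$ is a vector of $\widetilde\pi$.
The $H\times H$-invariant distribution
$$\Theta(\varphi)=\widetilde\ell\big(\ell\circ\pi(\varphi)\big)$$
is called a relative (or spherical) character.
If $\ell,\widetilde\ell$ transform under unitary characters of $H$ instead, we call $\Theta$ a twisted relative character.
\end{definition}

For a group pair, where $\theta$ exchanges the factors of $\bH\times\bH$, the relative characters of irreducible representations are the usual characters.
Harish-Chandra proved that these are locally integrable functions \cite{HC}.
This can fail for other symmetric pairs \cite{RR}, and the problem is to determine the pairs for which it holds.
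The answer is given by a condition which Sekiguchi introduced in his work over the real numbers \cite{Sek}.

\begin{definition}
Over $\overline F$, let $\bA\subset\bG$ be maximal among the tori on which $\theta$ acts by inversion.
For a nontrivial character $\alpha$ of $\bA$, let $m_\alpha$ be its multiplicity in $\fg$.
The pair is called nice if $m_\alpha+m_{2\alpha}\leq 2$ for all $\alpha$.
\end{definition}

The irreducible nice pairs are the group pairs, the split pairs (those for which $\bA$ is a maximal torus), and the pairs $(\mathfrak{sl}_{2m},\mathfrak{s}(\mathfrak{gl}_m\times\mathfrak{gl}_m))$, $(\mathfrak{so}_{2m+2},\mathfrak{so}_{m+2}\times\mathfrak{so}_m)$ and $(\mathfrak{e}_6,\mathfrak{sl}_6\times\mathfrak{sl}_2)$; see \cite{Sek,LS}.

\begin{theorem}
\label{IntroTheorem}
For a symmetric pair $(\bG,\theta)$ over $F$, the following are equivalent:
\begin{enumerate}
\item The pair is nice.
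\item For every finite extension $F'/F$, every relative character on $\bG(F')$ is given by a locally integrable function.
\end{enumerate}
\end{theorem}

The extension $F'$ cannot be omitted.
For instance, relative characters are locally constant when $H$ is compact, whether or not the pair is nice.
Over a fixed field we have a quantitative statement, which needs three more definitions.

\begin{definition}
Let $\cN\subset\fs$ be the set of nilpotent elements.
Each $e\in\cN$ lies in an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\fh$ and $f\in\fs$, where we take $h=f=0$ if $e=0$.
Writing $\fs^e$ for the centralizer of $e$ in $\fs$, we put
$$\nu(e)=\tfrac12\,\tr\big(\ad h+2\mid\fs^e\big).$$
\end{definition}

\begin{definition}
We call $g\in G$ a semisimple point if $x=g\theta(g)^{-1}$ is semisimple, and we then write $\bG_x$ for the connected centralizer of $x$.
For a $\theta$-stable connected reductive subgroup $\bL$, put $H_{\bL}=\bL^\theta(F)$ and $\fs_{\bL}=\fs\cap\fl$.
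A descendant is a subgroup obtained from some $\bG_x$ by a finite number of steps, each of which replaces $\bL$ by its derived group or by the centralizer in $\bL$ of a semisimple element of $\fs_{\bL}$.
We put
$$\sigma=\min_{\bL,\,e}\ \frac{\nu(e)}{\dim\fs_{\bL}}.$$
Here $\bL$ runs over the semisimple descendants with $\fs_{\bL}\neq0$, the element $e\in\fs_{\bL}$ is nilpotent, and $\nu(e)$ is computed in $\bL$.
If there is no such $\bL$, we put $\sigma=1$.
\end{definition}

\begin{definition}
A distribution on $G$ (respectively $\fs$) is equivariant if it transforms under a unitary character of $H\times H$ (respectively $H$).
We call it admissible if, in addition, its wave front set at every point consists of nilpotent elements.
\end{definition}

Twisted relative characters are admissible by a theorem of Aizenbud, Gourevitch and Sayag (Theorem \ref{AGS}).

\begin{theorem}
\label{MainTheorem}
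Let $(\bG,\theta)$ be a symmetric pair over $F$.
Suppose $1\leq p<\infty$ and $p(1-\sigma)<\sigma$.
Then every admissible distribution on $G$ or on $\fs$ is given by a function in $L^p_{loc}$.
\end{theorem}

For nice pairs this has the following consequences.

\begin{theorem}
\label{NiceTheorem}
Let $(\bG,\theta)$ be nice, let $n=\dim\fs$, and suppose $p\geq1$ satisfies $(n-1)p<n+1$.
\begin{enumerate}
\item Every twisted relative character lies in $L^p_{loc}(G)$.
\item Let $T$ be an equivariant distribution on $\fs$ such that the eigenvalues of the elements of its support are bounded, for example an orbital integral.
Then $\widehat T\in L^p_{loc}(\fs)$.
\item If all regular semisimple orbital integrals of a test function on $G$ (respectively $\fs$) vanish, then it is killed by every $H\times H$-invariant (respectively $H$-invariant) distribution.
\end{enumerate}
\end{theorem}

Rader and Rallis \cite{RR} carried Howe's finiteness theorem and the local character expansion \cite{Howe,HC} over to all symmetric pairs, and found that the rest of Harish-Chandra's theory can break down in rank one.
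Local integrability has been proved one family at a time: by Hakim for Galois pairs \cite{Hak}, by Guo for $GL_{2m}(F)/GL_m(F')$ with $F'/F$ quadratic \cite{Guo}, and by Xue for $GL_{2m}/GL_m\times GL_m$ \cite{Xue}.
Zhang treated Fourier transforms of orbital integrals in the last two settings \cite{Zha}, and Glazer, Gordon and Hendel obtained $L^{1+\e}$ bounds for group pairs \cite{GGH}.
To our knowledge, Theorem \ref{NiceTheorem} is new for $GL_m/O_m$, $Sp_{2m}/GL_m$ and the orthogonal pairs outside low rank, and for the exceptional pairs.
The necessity in Theorem \ref{IntroTheorem} also appears to be new.

Over the real numbers, invariant eigendistributions on $\fs$ were studied for nice pairs by Sekiguchi \cite{Sek}, Levasseur and Stafford \cite{LS}, and Galina and Laurent \cite{GL}.
We borrow from them, and from Atiyah \cite{At}, the idea of comparing a degree of homogeneity with the weights on a Slodowy slice.
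Aizenbud used Sekiguchi's inequality for these weights to prove vanishing theorems over $F$ \cite{Aiz}.

The proof of Theorem \ref{MainTheorem} does not estimate any orbital integral.
Near a semisimple point, an admissible distribution is a sum of quasi-homogeneous ones whose degrees are known.
Two inductions then reduce the problem to a distribution with an isolated singularity, and that case is a geometric series.
For the converse, we show that every admissible germ is the germ of a relative character, and we write down a non-integrable germ in rank one.

\subsection{Conventions}

\begin{itemize}
\item We fix a uniformizer $\varpi$, put $q=|\varpi|^{-1}$, and fix a nontrivial additive character $\psi$ of $F$.
The residue characteristic is arbitrary.

\item $\cS(X)$ is the space of locally constant compactly supported functions on $X$.
Distributions are identified with generalized functions by means of Haar measures, and carry the weak topology.

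\item We fix a faithful representation of $\bG\rtimes\langle\theta\rangle$ and put $B(Y,Z)=\tr(YZ)$.
This form is nondegenerate on the Lie algebra of every reductive subgroup, and we use it to identify vectors with covectors.
We identify $T_gG$ with $\fg$ through $Y\mapsto\exp(Y)g$.

\item We put $\psi_Z(Y)=\psi(B(Z,Y))$.
For a lattice $L$, the dual lattice $L^\perp$ consists of the $Z$ with $\psi_Z|_L=1$.
Fourier transforms use self-dual measures.

\item $r(Z)$ is the largest absolute value of an eigenvalue of $Z$.
The function $r$ is conjugation invariant, vanishes exactly on the nilpotent elements, and is locally constant elsewhere.

\item A distribution $u$ on an open set $U\subset\fs$ is $\chi$-equivariant if $u(yY)=\chi(y)u(Y)$ on $U\cap y^{-1}U$ for every $y\in H$.
Characters $\chi$ are smooth and unitary.

\item We put $(Du)(Y)=u(\varpi Y)$.
A distribution $u$ on $\fs$ is quasi-homogeneous of degree $d\in\mathbb R$ if $(D-\zeta)^Nu=0$ for some $N$ and some $\zeta\in\mathbb C$ with $|\zeta|=q^{-d}$.
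In this case $\widehat u$ is quasi-homogeneous of degree $-d-\dim\fs$.
\end{itemize}

\section{General Properties of Equivariant Distributions}

\begin{definition}
Let $u$ be a distribution defined near a point $Y$ of $\fs$ or $\fg$.
A nonzero vector $Z_0$ lies outside the wave front set $\WF_Y(u)$ if there are neighborhoods $U$ of $Y$ and $U'$ of $Z_0$ with the following property: for each $\varphi\in\cS(U)$, we have $u(\varphi\psi_{tZ})=0$ for all $Z\in U'$ once $|t|$ is large enough.
\end{definition}

Under analytic changes of coordinates, the wave front set transforms as a subset of the cotangent bundle \cite{Hei}.
It is therefore defined on manifolds.
Since a submersion is locally a projection, it commutes with pullback by submersions.

We will often change the cutoff $\varphi$.
If $L'\subset L$ are lattices and $Y\in L$, Fourier inversion on $L/L'$ gives
\begin{equation}
\label{Cutoff}
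\psi_Z1_{Y+L'}=\frac1{[L:L']}\sum_{W\in L'^\perp/L^\perp}\psi_W(-Y)\,\psi_{Z+W}1_L .
\end{equation}

\begin{lemma}
\label{BoundedSupport}
Let $T$ be a distribution on $\fs$ such that $r$ is bounded on its support.
Then $\WF_Y(\widehat T)\subset\cN$ for every $Y\in\fs$.
\end{lemma}

\begin{proof}
Let $Z_0\notin\cN$, and let $U'$ be a compact open neighborhood of $Z_0$ on which $r$ is constant.
For $\varphi\in\cS(\fs)$, the Fourier transform of $\varphi\psi_{tZ}$ is supported in $-tZ+\operatorname{Supp}\widehat\varphi$.
For $Z\in U'$ and large $|t|$ this set lies in $-tU'$, where $r=|t|\,r(Z_0)$.
So it misses the support of $T$.
\end{proof}

Next, we recall how to restrict an equivariant distribution to a transversal.

\begin{lemma}
\label{Restriction}
Let an $F$-analytic group $J$ act on a manifold $X$, and let $\Theta$ be a $\chi$-equivariant distribution on $X$.
Let $S\subset X$ be a submanifold such that $J\times S\to X$ is a submersion.
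The pullback of $\Theta$ has the form $\chi\otimes\Theta_S$ for a unique distribution $\Theta_S$ on $S$, which depends continuously on $\Theta$.
For $y\in S$, the following hold:
\begin{enumerate}
\item $\Theta$ is zero (respectively $L^p$) near $y$ if and only if $\Theta_S$ is.
\item $\WF_y(\Theta)$ is conormal to the orbit of $y$, and its restriction to $T_yS$ is $\WF_y(\Theta_S)$.
\item Let $\gamma$ be the composite of an element $j\in J$ with an automorphism of $X$ commuting with $J$.
If $\gamma$ maps an open set $S'\subset S$ into $S$, then $\gamma^*\Theta_S=(\gamma^*\Theta)_S$ on $S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
After division by $\chi$, the pullback is invariant under left translations of $J$, so it is pulled back from $S$.
The first two claims follow because both maps out of $J\times S$ are submersions and $\chi$ is locally constant.
The third follows from uniqueness and the identity $\gamma(j'y)=(jj'j^{-1})\gamma(y)$.
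\end{proof}

\begin{lemma}
\label{Descent}
Let $\Theta$ be an equivariant distribution on $G$ or on $\fs$, and let $y$ be a semisimple point of $G$ or a semisimple element of $\fs$.
Let $\bL$ be the connected centralizer of $y\theta(y)^{-1}$ or of $y$, respectively.
\begin{enumerate}
\item For a small lattice $U\subset\fs_{\bL}$, Lemma \ref{Restriction} applies to $S=\exp(U)y$ or $S=y+U$.
The resulting distribution $u$ on $U$ is equivariant for $H_{\bL}$, and $\WF_0(u)=\WF_y(\Theta)$.
\item Every $H\times H$-orbit in $G$, and every $H$-orbit in $\fs$, has such a point $y$ in its closure.
\end{enumerate}
\end{lemma}

\begin{proof}
On $G$, the conormal space to the orbit of $y$ is $\fs\cap\Ad(y)\fs=\fs_{\bL}$.
As $B$ is nondegenerate on $\fs_{\bL}$, this space is also a complement to the tangent space of the orbit.
So the action map is a submersion for small $U$.
For $k\in H_{\bL}$ we have $y^{-1}ky\in H$, and $(k,y^{-1}ky)$ sends $\exp(Y)y$ to $\exp(kY)y$.
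The first claim now follows from Lemma \ref{Restriction}.
On $\fs$, the conormal space is $[\fh,y]^\perp=\fs_{\bL}$, and the argument is the same.

For the second claim, let $g\in G$ and write the Jordan decomposition of $g\theta(g)^{-1}$ as $x\exp(2e)$.
Then $e\in\fs$ is nilpotent and commutes with $x$.
The point $y=\exp(-e)g$ satisfies $y\theta(y)^{-1}=x$.
By Theorem \ref{Structure}, $H_{\bL}$ moves $e$ arbitrarily close to $0$, and hence moves $g=\exp(e)y$ arbitrarily close to $y$.
On $\fs$ we use the additive Jordan decomposition in the same way.
\end{proof}

\section{Germs at the Origin}

Fix a symmetric pair and a character $\chi$ of $H$.
Let $\cG$ be the space of germs at $0\in\fs$ of $\chi$-equivariant distributions $u$ with $\WF_0(u)\subset\cN$.
In the first subsection we prove a finiteness lemma, and in the second we use it to describe $\cG$.
These are forms of the results of Howe, Harish-Chandra, and Rader and Rallis \cite{Howe,HC,RR}, and the argument for Lemma \ref{Finiteness} is theirs.
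We give proofs because our only hypothesis is on the wave front set at one point.

\subsection{Finiteness}

\begin{lemma}
\label{Adapted}
There is a lattice $M\subset\fs$ with the following property, where $|\cdot|$ is the norm with unit ball $M$ and values in $q^{\mathbb Z}\cup\{0\}$.
For each nonzero $e\in\cN$, there is $a\in H$ such that
$$|ae|<|e|\qquad\text{and}\qquad a^{-1}M\subset M+[\fh,e].$$
\end{lemma}

\begin{proof}
Let $\mathbf T$ be a maximal split torus of $\bH^\circ$, and let $P\supset\mathbf T(F)$ be a minimal parabolic subgroup.
Let $K$ be the parahoric subgroup of a special vertex in the apartment of $\mathbf T$, so that $\bH^\circ(F)=KP$.
By \cite{BT}, $K$ is the group of integral points of a smooth affine model of $\bH^\circ$ which contains the split model of $\mathbf T$.
Choose a lattice $M$ stable under this model \cite[I.10.4]{Jan}.
Then $M$ is $K$-stable and is the direct sum of its intersections with the weight spaces of $\mathbf T$.

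Let $\lambda$ be the cocharacter attached to a triple $(e,h,f)$, and let $\fs_+$ be the sum of its positive weight spaces in $\fs$.
By the representation theory of $\mathfrak{sl}_2$, we have $e\in\fs_+\subset[\fh,e]$.
Write $\lambda$ as the conjugate of a dominant cocharacter $\lambda_0$ of $\mathbf T$ by an element $kb$, with $k\in K$ and $b\in P$.
Since $P$ preserves the sum of the positive weight spaces of $\lambda_0$, the corresponding sum for $\mu=k\lambda_0k^{-1}$ is again $\fs_+$.
The lattice $M$ is graded by $\mu$, so $a=\mu(\varpi)$ has both properties.
\end{proof}

Put $L=M^\perp$.
For $0<\e<1$, consider the cone
$$C=\{Z\in\fs\mid\dist(Z,\cN)\leq\e|Z|\}.$$
By the ultrametric inequality, if $Z\notin C$ and $|W|\leq\e|Z|$, then $Z+W\notin C$ and $|Z+W|=|Z|$.
The unit vectors outside $C$ form a compact set.
Let $E$ be the space of $\chi$-equivariant distributions $u$ on $L$ such that
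$$u(\psi_Z1_L)=0\quad\text{whenever } Z\notin C \text{ and } |Z|\geq\e^{-1}.$$

\begin{lemma}
\label{Finiteness}
If $\e$ is small enough, then $E$ is finite dimensional.
\end{lemma}

\begin{proof}
For $u\in E$, put $c(Z)=u(\psi_Z1_L)$.
This function determines $u$.
It is invariant under translation by $M$, and under the open subgroup of $\ker\chi$ which stabilizes $L$.

Fix $e\in\cN$ with $|e|=1$, and take $a$ from Lemma \ref{Adapted}.
Put $L'=L\cap a^{-1}L$, so that $L'^\perp=M+a^{-1}M$.
The finite group $L'^\perp/M$ has representatives of the form $[Y_i,e]$ with $Y_i\in\fh$.
Let $Z=tZ_0$, where $Z_0$ is close to $e$ and $|t|$ is large.
Then
$$\Ad(\exp(t^{-1}Y_i))Z=Z+[Y_i,Z_0]+O(|t|^{-1})\in Z+[Y_i,e]+M .$$
So $c$ is constant on $Z+L'^\perp$.
By \eqref{Cutoff} and equivariance,
$$c(Z)=u(\psi_Z1_{L'})=\chi(a)^{-1}u(\psi_{aZ}1_{aL'})=\frac{\chi(a)^{-1}}{[L:aL']}\sum_{W\in(aL')^\perp/M}c(aZ+W).$$
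Since $|ae|<1$, every $aZ+W$ in this sum has norm less than $|Z|$, provided again that $Z_0$ is close to $e$ and $|t|$ is large.
Neither proviso depends on $u$ or on $\e$.

The unit vectors of $\cN$ form a compact set.
Hence there are $\e$ and $R\geq\e^{-1}$ such that, for every $Z\in C$ with $|Z|>R$, the value $c(Z)$ is a linear combination of values at vectors of smaller norm.
For $Z\notin C$ with $|Z|>R$ we have $c(Z)=0$.
By induction on $|Z|$, the function $c$ is determined by its values on the finite set $\{|Z|\leq R\}/M$.
\end{proof}

From now on $\e$, $C$ and $E$ are fixed as in Lemma \ref{Finiteness}.

\subsection{Quasi-Homogeneity}

\begin{lemma}
\label{Dilation}
Let $u$ be a $\chi$-equivariant distribution near $0$ with $\WF_0(u)\subset C$.
Then $(D^ku)|_L\in E$ for all large $k$.
\end{lemma}

\begin{proof}
By compactness, there are a lattice $L_1$ and a number $R_1$ such that $u(\psi_Z1_{L_1})=0$ for all $Z\notin C$ with $|Z|\geq R_1$.
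Take $k$ with $\varpi^kL\subset L_1$ and $q^k\geq R_1$.
The number $(D^ku)(\psi_Z1_L)$ is a multiple of $u(\psi_{\varpi^{-k}Z}1_{\varpi^kL})$.
By \eqref{Cutoff}, it is a linear combination of the numbers $u(\psi_{\varpi^{-k}(Z+W)}1_{L_1})$ with $|W|\leq1$.
These vanish if $Z\notin C$ and $|Z|\geq\e^{-1}$.
\end{proof}

\begin{theorem}
\label{Germs}
The space $\cG$ is finite dimensional.
It is spanned by the germs of quasi-homogeneous $\chi$-equivariant distributions on $\fs$ whose Fourier transforms are supported in $\cN$.
\end{theorem}

\begin{proof}
The operator $D$ is bijective on $\cG$.
By Lemma \ref{Dilation}, a power of $D$ maps any finite subset of $\cG$ into the space of germs of elements of $E$.
Thus $\dim\cG\leq\dim E$.

Let $\vec u$ be a column vector of distributions representing a basis of $\cG$.
On a small lattice $L_1$ we have $D\vec u=A\vec u$ for an invertible matrix $A$.
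The distributions $A^{-k}D^k\vec u$ on $\varpi^{-k}L_1$ are compatible as $k$ grows.
They extend $\vec u$ to a $\chi$-equivariant vector of distributions on $\fs$ with $D\vec u=A\vec u$.
Putting $A$ in Jordan form makes its entries quasi-homogeneous.

Let $Z_0\notin\cN$.
There are a neighborhood $U'$ of $Z_0$ and a lattice $L_2$ such that $\vec u(\psi_{\varpi^{-k}Z}1_{L_2})=0$ for all $Z\in U'$ and all large $k$.
This says that $D^k\vec u$ kills $\psi_Z1_{\varpi^{-k}L_2}$.
Since $A$ is invertible, $\vec u$ kills it too.
So the Fourier transform of $\vec u$ kills $1_{Z+\varpi^kL_2^\perp}$ for all $Z\in U'$ and all large $k$, and therefore vanishes on $U'$.
\end{proof}

\section{Reduction to an Isolated Singularity}

Here we deduce Theorem \ref{MainTheorem} from the following statement, which is proved in Section \ref{LocalSection}.

\begin{theorem}
\label{LocalModel}
Let $\gamma(x_1,\ldots,x_m)=(\varpi^{a_1}x_1,\ldots,\varpi^{a_m}x_m)$, where $m$ and the $a_i$ are positive integers, and put $\Delta=q^{-\sum a_i}$.
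Let $v$ be a distribution on $F^m$ with $(\gamma^*-\zeta)^Nv=0$ for some $N$ and some $\zeta\neq0$.
Suppose that $1\leq p<\infty$, that $v$ is locally $L^p$ on a punctured neighborhood of $0$, and that $|\zeta|^p\Delta<1$.
Then $v$ is given by an $L^p$ function near $0$.
\end{theorem}

The first subsection finds the degrees which can occur in Theorem \ref{Germs}.
The second carries out the induction.

\subsection{Slodowy Slices}

Suppose $\fs\neq0$.
Let $e\in\cN$, with triple $(e,h,f)$ and cocharacter $\lambda$.
We have $\fs=[\fh,e]\oplus\fs^f$, and $B$ pairs $\fs^f$ perfectly with $\fs^e$.
Put
$$S=e+\fs^f,\qquad\gamma(Y)=\varpi^2\lambda(\varpi)^{-1}Y .$$
The map $\gamma$ fixes $e$.
It acts on $\fs^f$ diagonally with eigenvalues $\varpi^{j+2}$, where $j\geq0$ runs over the eigenvalues of $\ad h$ on $\fs^e$.
So $(S,\gamma)$ has the form considered in Theorem \ref{LocalModel}, with origin $e$ and
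$$\Delta=q^{-2\nu(e)}.$$
The map $H\times S\to\fs$ is a submersion near $(1,e)$, and hence everywhere, because $\gamma$ contracts $S$ to $e$.
Near $e$, the slice meets the orbit of $e$ only at $e$.

Suppose $u$ is equivariant and quasi-homogeneous of degree $d$.
Since $\gamma^*u=\chi(\lambda(\varpi))^{-1}D^2u$ and $\chi$ is unitary, Lemma \ref{Restriction} gives
\begin{equation}
\label{SliceEigenvalue}
(\gamma^*-\zeta)^Nu_S=0\qquad\text{for some $N$ and some $\zeta$ with } |\zeta|=q^{-2d}.
\end{equation}

\begin{lemma}
\label{Degrees}
Let $T\neq0$ be an equivariant distribution supported in $\cN$ and quasi-homogeneous of degree $d$.
Then $d=-\nu(e)$ for some $e\in\cN$.
\end{lemma}

\begin{proof}
By Theorem \ref{Structure}, there is an $e$ whose orbit is open in the support of $T$.
Near $e$, the support of $T_S$ is then exactly $\{e\}$, so $T_S$ is a nonzero multiple of $\delta_e$ there.
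Since $\gamma^*\delta_e=\Delta^{-1}\delta_e$, equation \eqref{SliceEigenvalue} gives $q^{-2d}=q^{2\nu(e)}$.
\end{proof}

\subsection{Proof of Theorem \ref{MainTheorem}}

The set of points near which an equivariant distribution is $L^p$ is open and invariant.
By Lemma \ref{Descent}, Theorem \ref{MainTheorem} therefore follows from the next lemma.

\begin{lemma}
Suppose $1\leq p<\infty$ and $p(1-\sigma)<\sigma$.
For every descendant $\bL$ and every character of $H_{\bL}$, each germ in the corresponding space $\cG$ is $L^p$.
\end{lemma}

\begin{proof}
We use induction on $\dim\bL$.
Put $n=\dim\fs_{\bL}$.
There is nothing to prove if $n=0$.
By Theorem \ref{Germs}, it is enough to treat a nonzero equivariant distribution $u$ on $\fs_{\bL}$, quasi-homogeneous of some degree $d$, such that $\widehat u$ has nilpotent support.
By Lemma \ref{BoundedSupport}, $u$ is admissible.

Suppose $\bL$ is not semisimple.
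The support of $\widehat u$ lies in $[\fl,\fl]$, so $u$ is invariant under translation by the central part of $\fs_{\bL}$.
It is thus pulled back from a distribution of the same kind for the derived group, and the induction hypothesis applies.

Now suppose $\bL$ is semisimple.
Let $\Sigma$ be the closed invariant set of points near which $u$ is not $L^p$.
The centralizer of a nonzero semisimple element is a smaller descendant.
By Lemma \ref{Descent} and the induction hypothesis, $\Sigma$ contains no such element.
Since the closure of an orbit contains the semisimple parts of its elements, $\Sigma$ consists of nilpotent elements.

Assume $\Sigma$ is nonempty, and choose $e$ whose orbit is open in $\Sigma$.
Then $u_S$ is locally $L^p$ on a punctured neighborhood of $e$ in the Slodowy slice $S$.
Lemma \ref{Degrees}, applied to $\widehat u$, gives $d=\nu(e')-n$ for some nilpotent $e'$.
Therefore
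$$pd+\nu(e)\geq n\big(\sigma-p(1-\sigma)\big)>0 .$$
In the notation of \eqref{SliceEigenvalue}, this says that $|\zeta|^p\Delta<1$.
By Theorem \ref{LocalModel}, $u_S$ is $L^p$ near $e$.
By Lemma \ref{Restriction} so is $u$, which contradicts $e\in\Sigma$.
\end{proof}

\section{Proof for an Isolated Singularity}
\label{LocalSection}

\begin{proof}[Proof of Theorem \ref{LocalModel}]
Choose a ball $\Lambda$ about $0$ such that $v$ is given on $\Lambda\setminus\{0\}$ by a locally $L^p$ function $v_0$.
Let $A=\Lambda\setminus\gamma\Lambda$.
The compact sets $\gamma^kA$, for $k\geq0$, partition $\Lambda\setminus\{0\}$.
We have
$$(\gamma^*)^kv=\sum_{j<N}\binom kj\zeta^{k-j}(\gamma^*-\zeta)^jv,$$
and each $(\gamma^*-\zeta)^jv$ is $L^p$ on $A$.
Hence
$$\int_{\gamma^kA}|v_0|^p=\Delta^k\int_A|(\gamma^*)^kv_0|^p=O\big((1+k)^{Np}(|\zeta|^p\Delta)^k\big).$$
The sum over $k$ converges, so $v_0\in L^p(\Lambda)$.

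On $\Lambda$, the difference $v-v_0$ is supported at the origin, so it equals $b\delta_0$ for some $b\in\mathbb C$.
The function $(\gamma^*-\zeta)^Nv_0$ vanishes almost everywhere on $\Lambda$.
It follows that $b(\Delta^{-1}-\zeta)^N=0$.
But $|\zeta|<\Delta^{-1/p}\leq\Delta^{-1}$, so $b=0$.
\end{proof}

\section{Nice Pairs}

This section proves Theorem \ref{NiceTheorem}, and with it the implication $(1)\Rightarrow(2)$ of Theorem \ref{IntroTheorem}.
We first bound $\sigma$, and then turn to orbital integrals.

\subsection{A Lower Bound for \texorpdfstring{$\sigma$}{sigma}}

Over $\overline F$, every semisimple element used to form a descendant lies in some $\bA$ or in its Lie algebra (Theorem \ref{Structure}).
The Lie algebra of its centralizer is then a sum of entire weight spaces of $\bA$.
Passing to the derived group does not change the multiplicities either.
So the descendants of a nice pair are nice.

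\begin{lemma}
\label{Inequality}
Suppose the pair is nice, $\fg$ is semisimple, and $\fs\neq0$.
Then $2\nu(e)\geq\dim\fs+1$ for every $e\in\cN$.
\end{lemma}

\begin{proof}
We work over $\overline F$ and use induction on $\dim\fg$.
For a subspace $V\subset\fg$ stable under $\theta$ and under the triple $(e,h,f)$, put
$$\delta(V)=\tr(\ad h+2\mid V\cap\fs^e)-\dim(V\cap\fs).$$
This integer is additive in direct sums, and we must show that $\delta(\fg)>0$.

Let $\mathfrak c$ be the centralizer of the triple.
If $\mathfrak c\cap\fs=0$, then $\ad h$ has positive eigenvalues on $\fs^e$.
So $\fs^e$ consists of nilpotent elements, and Theorem \ref{Sekiguchi} applies.

Otherwise, $\mathfrak c\cap\fs$ contains an element which is not nilpotent, because $B$ is nondegenerate on it.
Let $Y\in\mathfrak c\cap\fs$ be the semisimple part of that element.
Let $\fl$ be the centralizer of $Y$, and let $\fz(\fl)$ be its center.
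Then
$$\fg=\fz(\fl)\oplus[\fl,\fl]\oplus[Y,\fg].$$
We have $\delta(\fz(\fl))=\dim(\fz(\fl)\cap\fs)>0$, and $\delta([\fl,\fl])\geq0$ by induction.
On $V=[Y,\fg]$, the operator $\ad Y$ is invertible, commutes with the triple, and exchanges the two eigenspaces of $\theta$.
Hence
$$2\delta(V)=\tr(\ad h+2\mid V^e)-\dim V=\dim V^e\geq0. \qedhere$$
\end{proof}

For a nice pair with $n=\dim\fs>0$, we conclude that $\sigma\geq\frac{n+1}{2n}$.
So Theorem \ref{MainTheorem} applies whenever $(n-1)p<n+1$.
Together with Theorem \ref{AGS} and Lemma \ref{BoundedSupport}, this proves the first two parts of Theorem \ref{NiceTheorem}.

\subsection{Density of Orbital Integrals}

Given a group action, call a test function negligible if it is killed by every invariant locally integrable function.
Almost every fiber of the invariant-theoretic quotient map of $G$ or $\fs$ is a finite union of regular semisimple orbits, and its Gelfand--Leray measure is invariant.
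By Fubini's theorem, a test function whose regular semisimple orbital integrals vanish is negligible.
So it suffices to show that invariant distributions kill negligible functions.

\begin{lemma}
\label{LinearDensity}
Let $\bL$ be a descendant of a nice pair, and let $J\subset H$ be a subgroup which normalizes $\bL$ and contains $H_{\bL}$.
If $\varphi\in\cS(\fs_{\bL})$ is negligible for $J$, then it is killed by every $J$-invariant distribution.
\end{lemma}

\begin{proof}
Let $T$ be $J$-invariant.
Choose $R>0$ such that the open and closed set $\{r\leq R\}$ contains the support of $\widehat\varphi$, and put $T'=1_{\{r\leq R\}}T$.
By the second part of Theorem \ref{NiceTheorem}, $\widehat{T'}$ is an invariant locally integrable function.
So $T(\widehat\varphi)=\widehat{T'}(\varphi)=0$.
Thus $\widehat\varphi$ is killed by all invariant distributions, and in particular it is negligible.
Repeating the argument three more times brings us back to $\varphi$.
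\end{proof}

Taking $\bL=\bG$ proves the third part of Theorem \ref{NiceTheorem} on $\fs$.
Now let $\varphi\in\cS(G)$ be negligible.
By Lemma \ref{Descent}, the open and closed invariant sets $\Omega=(H\times H)\times^JS$ of Theorem \ref{Luna} cover $G$.
Multiplying by the characteristic function of an open and closed invariant set preserves negligibility, so we may assume that $\varphi\in\cS(\Omega)$.

The map $\Theta\mapsto\Theta_S$ is a bijection from invariant distributions on $\Omega$ to $J$-invariant distributions on $S$, and it matches the locally integrable ones.
Writing $\varphi$ as the pushforward of a test function on $H\times H\times S$, we find $\varphi'\in\cS(S)$ with $\Theta(\varphi)=\Theta_S(\varphi')$ for all invariant $\Theta$.
So $\varphi'$ is negligible.
Since $S$ is open and closed in $\fs_{\bL}$, Lemma \ref{LinearDensity} gives $\Theta(\varphi)=0$.
This completes the proof of Theorem \ref{NiceTheorem}.

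\section{Construction of Non-Integrable Relative Characters}

It remains to prove the implication $(2)\Rightarrow(1)$ of Theorem \ref{IntroTheorem}.
The main step is the following theorem, which holds for every symmetric pair.

\begin{theorem}
\label{Realization}
Let $g\in G$ be a semisimple point.
Let $\Theta_0$ be an $H\times H$-invariant distribution on $G$ such that $\WF_g(\Theta_0)$ consists of nilpotent elements.
Then $\Theta_0$ agrees near $g$ with a relative character.
\end{theorem}

In the first subsection we construct idempotents of the Bernstein center which preserve bounds on wave front sets.
In the second we prove Theorem \ref{Realization}, and in the third we apply it to a non-integrable $\Theta_0$.
The facts we need about the Bernstein center are collected in Appendix \ref{CenterAppendix}.

\subsection{Idempotents}

Fix a lattice $\Lambda\subset\fg$, and give $\fg$ the norm with unit ball $\Lambda^\perp$.
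Put $\Lambda_m=\varpi^m\Lambda$.
For large $m$, the set $K_m=\exp\Lambda_m$ is a compact open subgroup of $G$.
Fix $0<\e'<1$.
Let $C'$ be the set of $Z\in\fg$ within distance $\e'|Z|$ of a nilpotent element, and put
$$\cE_R=\{Z\in\fg\setminus C'\mid |Z|\geq R\}.$$
For $|Z|=q^j$, let $m(Z)=\lceil2j/3\rceil$.
If $j$ is large, the Campbell--Hausdorff formula shows that $\exp Y\mapsto\psi_Z(Y)$ is a character of $K_{m(Z)}$.
Let $\eta_Z\in\cS(G)$ be its extension by zero.

\begin{lemma}
\label{Packets}
Let $m_1$ be large, and let $R$ be large in terms of $m_1$.
Identify $K_{m_1}$ with $\Lambda_{m_1}$ by the exponential map.
Then the following two families of functions have the same span:
$$\{\delta_k*\eta_Z\mid k\in K_{m_1},\ Z\in\cE_R\},\qquad\{\psi_Z1_{\Lambda_{m_1}}\mid Z\in\cE_R\}.$$
\end{lemma}

\begin{proof}
Uniformly for small $Y$ and $Y'$, we have
$$\log\big(\exp(-Y)\exp(Y+Y')\big)=A_YY'+O(|Y'|^2),$$
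where $A_Y=1+O(|Y|)$ is linear.
Take $m_1$ so large that, for all $Y\in\Lambda_{m_1}$, the transpose satisfies $|A_Y^tZ-Z|\leq\e'|Z|$.
Then $A_Y^t$ preserves norms and permutes $\cE_R$.
Also $A_Y$ preserves $\Lambda$, so $\exp(Y+\Lambda_m)=\exp(Y)K_m$ for large $m$.

For $m=m(Z)$ we have $|Z|q^{-2m}\to0$ as $|Z|\to\infty$, so $\psi_Z$ is trivial on the error term when $Y'\in\Lambda_m$.
Hence $\delta_{\exp Y}*\eta_Z$ is a nonzero multiple of $\psi_{A_Y^tZ}1_{Y+\Lambda_m}$.
Up to scalars, the first family therefore consists of the functions $\psi_Z1_{Y+\Lambda_{m(Z)}}$ with $Y\in\Lambda_{m_1}$ and $Z\in\cE_R$.
Each member of the second family is a sum of these.
The reverse inclusion follows from \eqref{Cutoff}, because the vectors $W$ occurring there satisfy $|W|\leq q^{m(Z)}\leq\e'|Z|$.
\end{proof}

The next proof uses Howe's intertwining argument \cite{Howe}.

\begin{lemma}
\label{Idempotents}
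For large $R$, there are elements $z_1,z_2,\ldots$ of the Bernstein center and numbers $R_i\geq R$ such that:
\begin{enumerate}
\item For each $\varphi\in\cS(G)$, we have $z_i\varphi=\varphi$ for large $i$.
\item For all $i$ and all $Z\in\cE_R$, the function $z_i\eta_Z$ is $0$ or $\eta_Z$.
\item For all $Z\in\cE_{R_i}$, we have $z_i\eta_Z=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $r$ is positive and locally constant on the compact set of unit vectors outside $C'$.
So $r(Z)$ is comparable to $|Z|$ on $\cE_R$.
Moreover, for large $R$ and $Z\in\cE_R$, the function $r$ is constant on $Z+\Lambda_{m(Z)}^\perp$.

Let $Z,Z'\in\cE_R$, and suppose $\eta_Z$ and $\eta_{Z'}$ have nonzero components in the same Bernstein block.
We claim that $r(Z)=r(Z')$.
By Lemma \ref{Blocks}, $\eta_Z*\delta_y*\eta_{Z'}\neq0$ for some $y\in G$.
So the character $\eta_Z$ agrees with the $y$-conjugate of $\eta_{Z'}$ on the intersection of their domains.
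Writing $m=m(Z)$ and $m'=m(Z')$, we obtain
$$Z-\Ad(y)Z'\in\big(\Lambda_m\cap\Ad(y)\Lambda_{m'}\big)^\perp=\Lambda_m^\perp+\Ad(y)\Lambda_{m'}^\perp .$$
Thus an element of $Z+\Lambda_m^\perp$ is conjugate to an element of $Z'+\Lambda_{m'}^\perp$, and the claim follows.

For each $t>0$, group together the blocks in which some $\eta_Z$, with $Z\in\cE_R$ and $r(Z)=t$, has a nonzero component.
By the claim, these groups are disjoint.
They are finite, because only finitely many distinct functions $\eta_Z$ have $r(Z)=t$.
Put each remaining block in a group of its own.
Enumerate the groups, and let $z_i$ be the projector onto the first $i$ of them.
The first two properties are immediate.
The third holds because $z_i$ involves only finitely many values of $t$.
\end{proof}

\subsection{Proof of Theorem \ref{Realization}}

Let $\bL$ be the connected centralizer of $g\theta(g)^{-1}$.
Let $L$, $C$ and $E$ be as in Lemma \ref{Finiteness}, for $\fs_{\bL}$ and the trivial character.
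By compactness, we may choose $\e'$ so that $C'\cap\fs_{\bL}\subset C$.
Given $m_1$ and $R$, let $\cA_R$ be the space of $H\times H$-invariant distributions on $G$ which kill
$$\delta_k*\eta_Z*\delta_g\qquad\text{for all } k\in K_{m_1},\ Z\in\cE_R .$$
By the hypothesis on $\WF_g(\Theta_0)$ and Lemma \ref{Packets}, we can fix $m_1$ and $R$ so that $\Theta_0\in\cA_R$ and both lemmas above apply.

\begin{lemma}
\label{Closure}
Let $R'\geq R$, and let $\cB\subset\cA_{R'}$ be a linear subspace.
Every element of the weak closure of $\cB$ agrees near $g$ with an element of $\cB$.
\end{lemma}

\begin{proof}
For $\Theta\in\cA_{R'}$, let $u_\Theta$ be its restriction to the slice of Lemma \ref{Descent}.
Lemma \ref{Packets} and \eqref{Cutoff} give $\WF_g(\Theta)\subset C'$.
Hence $\WF_0(u_\Theta)\subset C$.
By Lemma \ref{Dilation}, $\cA_{R'}$ is the union, over large $k$, of the closed subspaces
$$\{\Theta\in\cA_{R'}\mid (D^ku_\Theta)|_L\in E\}.$$
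Since $\cS(G)$ has countable dimension, $\cA_{R'}$ is a Fr\'echet space in the weak topology.
By Baire's theorem, one of these subspaces is all of $\cA_{R'}$.
For that $k$, the map $\Theta\mapsto(D^ku_\Theta)|_L$ is continuous and linear with finite dimensional target.
So $\cB$ and its closure have the same image.
By Lemma \ref{Restriction}, two distributions with the same image agree near $g$.
\end{proof}

We apply this lemma twice.
First, let $\cB$ be the span of the distributions $z_i\Theta_0$.
By the first two parts of Lemma \ref{Idempotents}, $\cB$ lies in $\cA_R$ and its closure contains $\Theta_0$.
So $\Theta_0$ agrees near $g$ with a finite linear combination of the $z_i\Theta_0$.

Next, fix $i$, and let $\cB$ consist of the distributions $z_i\Theta$ with $\Theta$ invariant and $\fz$-finite.
By the third part of Lemma \ref{Idempotents}, $\cB\subset\cA_{R_i}$.
By Theorem \ref{AGS}, its closure contains $z_i\Theta_0$.
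So $z_i\Theta_0$ agrees near $g$ with an invariant $\fz$-finite distribution.

The same is then true of $\Theta_0$.
By Theorem \ref{AGS}, such a distribution is a relative character.
This proves Theorem \ref{Realization}.

\subsection{A Non-Integrable Germ}

\begin{lemma}
\label{Quadric}
Let $Q$ be a nondegenerate isotropic quadratic form on a space $V$ of dimension $m\geq4$.
There is an $O(Q)$-invariant distribution $T$ supported in $\{Q=0\}$ such that $\widehat T$ is not given by an integrable function on any neighborhood of $0$.
\end{lemma}

\begin{proof}
Let $T$ be the Gelfand--Leray measure $|dY/dQ|$ on $\{Q=0\}\setminus\{0\}$.
Scaling a set by $\varpi$ multiplies its measure by $q^{2-m}<1$.
So $T$ is a nonzero locally finite measure on $V$, and $D\widehat T=q^{m-2}\widehat T$.

Suppose $\widehat T$ is integrable near $0$.
By homogeneity it is then locally integrable on $V$.
By Witt's theorem, it equals $\phi\circ Q$ almost everywhere, for a function $\phi$ on $F$ with $\phi(\varpi^2t)=q^{m-2}\phi(t)$.
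Since $Q$ is a submersion at a nonzero isotropic vector, $\phi$ is integrable near $0$.
However, the integral of $|\phi|$ over $\{q^{-2k-2}<|t|\leq q^{-2k}\}$ is $q^{(m-4)k}$ times its value for $k=0$.
As $m\geq4$, this forces $\phi=0$, and so $T=0$, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{IntroTheorem}]
Suppose the pair is not nice.
After a finite extension of $F$, we may assume that $\bA$ is defined and split over $F$.
Let $\fa$ be its Lie algebra, and choose an indivisible root $\alpha$ with $m_\alpha+m_{2\alpha}\geq3$.
Choose $g\in(\ker\alpha)^\circ(F)$ such that $\beta(g^2)\neq1$ for all roots $\beta$ not proportional to $\alpha$.
Then $g$ is a semisimple point, with $g\theta(g)^{-1}=g^2$.
For the connected centralizer $\bL$ of $g^2$, we have
$$\fs_{\bL}=\fa\oplus\{Y-\theta Y\mid Y\in\fg_\alpha\oplus\fg_{2\alpha}\}.$$
The central part of $\fs_{\bL}$ is the hyperplane $\ker d\alpha\subset\fa$.
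Its orthogonal complement $V=\fs\cap[\fl,\fl]$ has dimension $1+m_\alpha+m_{2\alpha}\geq4$.

Let $Q(Y)=B(Y,Y)$ on $V$.
The value of $Q$ at an element equals its value at the semisimple part.
Over $\overline F$, every semisimple element of $V$ is conjugate into the line $\fa\cap V$, on which $Q$ is nondegenerate.
So every zero of $Q$ is nilpotent.
After a further finite extension, we may assume that $Q$ is isotropic.

Take $T$ from Lemma \ref{Quadric}, regard it as a distribution on $\fs_{\bL}$, and let $u$ be its Fourier transform there.
By Lemma \ref{BoundedSupport}, $\WF_0(u)$ is nilpotent.
The stabilizer $J$ of $g$ preserves $V$ and $B$, so $u$ is $J$-invariant.
By Theorem \ref{Luna}, $u$ induces an $H\times H$-invariant distribution on an open and closed neighborhood of $g$.
Let $\Theta_0$ be its extension by zero.
By Lemma \ref{Restriction}, $\WF_g(\Theta_0)$ is nilpotent, and $\Theta_0$ is not an integrable function on any neighborhood of $g$.
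Theorem \ref{Realization} now gives a relative character which is not locally integrable.
\end{proof}

\appendix

\section{Recollections on Symmetric Pairs}

\begin{theorem}
\label{Structure}
Let $(\bG,\theta)$ be a symmetric pair over $F$.
\begin{enumerate}
\item The space $\fs$ contains the Jordan components of its elements.
Every $e\in\cN$ lies in a triple $(e,h,f)$ with $h\in\fh$ and $f\in\fs$.
The associated cocharacter $\lambda$ takes values in $\bH^\circ$, and $\lambda(t)e=t^2e$.
\item The set $\cN$ is a finite union of $H$-orbits, each a locally closed submanifold.
Consequently, every nonempty closed invariant subset of $\cN$ contains a relatively open orbit.
\item Over $\overline F$, every semisimple element of $\fs$ is $\bH$-conjugate into $\fa$.
If $g$ is a semisimple point, then $g\theta(g)^{-1}$ is $\bH$-conjugate into $\bA$, and $\bH g\bH$ is closed.
\end{enumerate}
\end{theorem}

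\begin{proof}
See \cite{KR,Ric} over $\overline F$, and \cite{RR,AG} for the passage to $F$.
\end{proof}

\begin{theorem}[Luna]
\label{Luna}
Let $g$ be a semisimple point, and put $x=g\theta(g)^{-1}$ and $\bL=\bG_x$.
Let $J$ be the stabilizer of $g$ in $H\times H$, identified with the centralizer of $x$ in $H$.
There is a $J$-stable submanifold $S\ni g$ with the following properties:
\begin{enumerate}
\item $(H\times H)\times^JS$ maps isomorphically onto an open and closed subset of $G$.
\item There is a $J$-equivariant isomorphism from $S$ onto an open and closed subset of $\fs_{\bL}$.
It sends $g$ to $0$, and its differential at $g$ is the projection along the tangent space of the orbit.
\end{enumerate}
\end{theorem}

\begin{proof}
Luna's theorem (\cite{Luna}; see \cite{AG} for the form over $F$) gives a slice $\mathbf S$ such that $(\bH\times\bH)\times^{\mathbf J}\mathbf S\to\bG$ and $\mathbf S\to\fs_{\bL}$ are base changes of \'etale maps between the invariant-theoretic quotients.
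In $(\mathbf S/\!/\mathbf J)(F)$, choose a compact open neighborhood of the image of $g$ on which both \'etale maps are injective.
Let $S$ be its preimage in $\mathbf S(F)$.
Both claims follow, since the $H\times H$-orbit of the base point is open and closed in $((\bH\times\bH)/\mathbf J)(F)$.
\end{proof}

\begin{theorem}[Sekiguchi]
\label{Sekiguchi}
Consider a nice pair over an algebraically closed field of characteristic zero, with $\fg$ semisimple and $\fs\neq0$.
Suppose $e\in\fs$ is nilpotent and $\fs^e$ consists of nilpotent elements.
Then $\tr(\ad h+2\mid\fs^e)>\dim\fs$.
\end{theorem}

\begin{proof}
This is \cite[Theorem 6.3]{Sek}; see also \cite{LS,Aiz}.
\end{proof}

\section{Recollections on the Bernstein Center}
\label{CenterAppendix}

The Bernstein center $\fz$ acts on $\cS(G)$, and by duality on distributions.
This action commutes with left and right translations.
The algebra $\cS(G)$ is the direct sum of countably many blocks, and the projector onto each block lies in $\fz$; see \cite{Ren}.
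A distribution $\Theta$ is $\fz$-finite if $\fz\Theta$ is finite dimensional.

\begin{lemma}
\label{Blocks}
If $\varphi_1,\varphi_2\in\cS(G)$ have nonzero components in the same block, then $\varphi_1*\delta_y*\varphi_2\neq0$ for some $y\in G$.
\end{lemma}

\begin{proof}
We use three standard facts from \cite{Ren}.
Irreducible representations separate the elements of $\cS(G)$.
The irreducible representations in a block are the subquotients of one algebraic family $I(\xi)$ of induced representations, where $\xi$ runs over a complex torus of unramified characters.
Finally, $I(\xi)$ is irreducible for a Zariski dense set of $\xi$.

By the first two facts, each $\varphi_i$ acts nontrivially on $I(\xi)$ for a nonempty Zariski open set of $\xi$.
By the third, both act nontrivially on a single irreducible representation.
The translates of the image of $\varphi_2$ span that representation, so $\varphi_1$ does not kill them all.
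\end{proof}

\begin{theorem}[Aizenbud--Gourevitch--Sayag]
\label{AGS}
Let $(\bG,\theta)$ be a symmetric pair over $F$.
\begin{enumerate}
\item The wave front set of a $\fz$-finite distribution on $G$ consists of nilpotent elements at every point.
This applies to all twisted relative characters.
\item The $\fz$-finite $H\times H$-invariant distributions are weakly dense in the space of all $H\times H$-invariant distributions.
They are exactly the relative characters of representations of finite length.
\end{enumerate}
\end{theorem}

\begin{proof}
See the main results stated in \cite[Section 1]{AGS}.
\end{proof}

\end{document}
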